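\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumerate}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[Isometric extension of bounded cocycles]
{Isometric extension of bounded cocycles over transformation groupoids}
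\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a group $H$, and a group $G$ obtained from it by adding finitely many generators and relations, we extend bounded cocycles from $H$ to $G$ without increasing their norm in three situations: for $L^2$-independent subgroups of free groups, for nonsingular systems of equations over free and free-by-cyclic groups, and for one equation over any locally indicable group. We deduce the isometry conjecture of Calegari and Walker: every injective homomorphism from the free group of rank two to a free group preserves stable commutator length. We also prove that simplicial volume is monotone under a ribbon concordance, as asked by Gordon, whenever the smaller knot is fibered or two-bridge, or the concordance has one saddle.
\end{abstract}

\maketitle

\section{Introduction}
A recurring theme of bounded cohomology is that invariants such as simplicial volume and stable commutator length are seminorms, which homomorphisms can only decrease \cite{Gromov, Calegari}. To show that a given homomorphism preserves them, one has to extend bounded cocycles without increasing their norm. A retraction does this, but most inclusions have none.

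In this paper we build such extensions from retractions which exist only over a transformation groupoid, and only approximately. We apply them to two problems.

The first concerns stable commutator length. Calegari and Walker \cite{CW} showed that a random homomorphism between free groups preserves $\scl$. Their isometry conjecture states that for \emph{every} injective homomorphism $\iota$ from the free group $F_2$ of rank two to a free group $F$,
\begin{equation}
\label{Isometry}
\scl_F (\iota (z)) = \scl_{F_2} (z)
\end{equation}
for all homologically trivial chains $z$. Marchand \cite{Marchand} proved the corresponding statement for homomorphisms induced by inclusions of surfaces. There are general extension theorems for hyperbolically embedded subgroups \cite{HullOsin, FPS}, but they lose a constant in the norm. We prove \eqref{Isometry} in full. More generally, we show that a finitely generated subgroup of a free group is isometrically embedded whenever it lies in no subgroup of smaller rank (Theorem \ref{SclThm}).

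The second problem comes from knot theory. Write $K_1 \geq K_0$ if there is a ribbon concordance from $K_1$ to $K_0$, and $\| K \|$ for the simplicial volume of the exterior of $K$. Gordon \cite[Section 6]{Gordon} asked whether
\begin{equation}
\label{GordonQ}
K_1 \geq K_0 \quad \Longrightarrow \quad \| K_1 \| \geq \| K_0 \| .
\end{equation}
The best result known to us is that of Agol and Ren \cite{AgolRen}, who proved \eqref{GordonQ} when $K_1$, and hence also $K_0$, is fibered. We prove it for arbitrary $K_1$ when $K_0$ is fibered or two-bridge, and for arbitrary $K_0$ and $K_1$ when the concordance has one saddle (Theorem \ref{RibbonThm}). We do not settle \eqref{GordonQ} in general.

In both problems one has a group
\begin{equation}
\label{Pres}
G = (H * F(x_1, \cdots, x_n)) / \ncl{w_1, \cdots, w_m},
\end{equation}
together with the Fox Jacobian $J = (\partial w_i / \partial x_j)$. If $J$ were split injective over the group ring, one could use the theory of groups acting on trees to produce a retraction. The difficulty is that $J$ is at best injective on $\ell^2$, and has no spectral gap. Already for the equation $x^2 = h$ it is the operator $1 + x$.

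So and Su \cite{SoSu} met a comparable difficulty in their construction of non-commutative analytic torsion forms. Building on \cite{AGS}, they work over the convolution algebra of a transformation groupoid, and write each error term as a product in which one factor is small in a norm defined by the trace, while the others are merely bounded. Our error estimate has a similar form. Here the bounded factor is the cocycle to be extended, and the small factor is the projection onto the set where the equations $w_i = 1$ have not been solved. The approximate solutions become arbitrarily long words, but a bounded cocycle does not see their length.

In Section 2 we prove this estimate and its analogues for coverings and subcomplexes. In Section 3 we split the Jacobian over an infinite cyclic cover of a finite cover, using a theorem of Kielak \cite{Kielak} and an argument of Fisher \cite{Fisher}. We then turn the resulting linear information into a retraction by the almost stability theorem of Dicks and Dunwoody \cite{DD}. Section 4 contains the three extension theorems. In Section 5 we deduce \eqref{Isometry} and the cases of \eqref{GordonQ} listed above, and show that simplicial volume is superadditive under band sums. The last section describes what remains open.

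\begin{nota}
All groups and complexes are countable. Bounded cochains are real valued and inhomogeneous, and $\| \cdot \|$ is the supremum norm on them. Modules are left modules, and paths are composed from left to right.
\end{nota}

\section{Bounded cochains on transformation groupoids}

\subsection{Towers and extension operators}
Let $W$ be a connected $2$-complex whose $2$-cells are attached along edge paths, and let $X \subset W$ be a subcomplex containing all vertices. Denote by $\Pi X$ the groupoid of homotopy classes of edge paths in $X$. Fix a group $H$ and a functor $\kappa : \Pi X \to H$.

A \emph{tower} is a connected complex $Y$ with a map to $W$ which is a finite composition of coverings and inclusions of subcomplexes. We write $X_Y$ for the preimage of $X$, and keep the name $\kappa$ for its pullback to $\Pi X_Y$. Let $C_b^k (\Pi Y)$ be the space of bounded functions on composable $k$-tuples in $\Pi Y$, with the usual differential $\delta$.

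\begin{dfn}
A tower $Y$ is \emph{admissible} if there is a cochain map $\Theta : C_b^\bullet (H) \to C_b^\bullet (\Pi Y)$ of norm at most one such that
\begin{equation}
\label{Restrict}
(\Theta c)(\gamma_1, \cdots, \gamma_k) = c (\kappa (\gamma_1), \cdots, \kappa (\gamma_k))
\end{equation}
for all composable paths $\gamma_i$ in $X_Y$.

A homomorphism $\iota : H \to G$ has the \emph{extension property} if there is a cochain map $\Theta : C_b^\bullet (H) \to C_b^\bullet (G)$ of norm at most one with $\iota^* \Theta = \id$.
\end{dfn}

The extension property implies that every class in $H_b^\bullet (H)$ is the pullback of a class of the same seminorm. By duality, $\iota$ then preserves the $\ell^1$-seminorm on real homology.

\begin{exam}
\label{PresExam}
Let $G$ be as in \eqref{Pres}. Let $X$ be a presentation complex of $H$, let $\kappa$ be the identity, and obtain $W$ by attaching cells for the $x_j$ and the $w_i$. Then $W$ is admissible if and only if $H \to G$ has the extension property.
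\end{exam}

\begin{lem}
\label{Limit}
Let $\Theta_j : C_b^\bullet (H) \to C_b^\bullet (\Pi Y)$ be degree preserving linear maps of norm at most one. Suppose that, for every $c$, the cochains $\delta \Theta_j c - \Theta_j \delta c$ tend to zero point-wise, and that \eqref{Restrict} holds in the limit $j \to \infty$. Then $Y$ is admissible.
\end{lem}
\begin{proof}
Take the point-wise limit of $\Theta_j c$ along a non-principal ultrafilter.
\end{proof}

\subsection{Errors of small trace}
Let $G$ be as in \eqref{Pres} and write $\Phi := H * F(x_1, \cdots, x_n)$. Suppose that $G$, and hence $\Phi$, acts from the right on a probability space $(B, \mu)$, preserving $\mu$. The convolution algebra of the groupoid $B \rtimes G$ carries the trace $\tr (\sum_g f^g g) := \int_B f^1 \, d\mu$.

Any measurable maps $a_1, \cdots, a_n : B \to H$ determine a unique map $\alpha : B \times \Phi \to H$ with
$$ \alpha (b, uv) = \alpha (b, u) \alpha (bu, v), \quad \alpha (b, x_j) = a_j (b), \quad \alpha (b, h) = h \text{ for } h \in H .$$
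Let $e_\alpha$ be the characteristic function of the set of $b$ for which some $\alpha (b, w_i)$ is non-trivial. Choose a lift $\tilde g \in \Phi$ of each $g \in G$, and define
\begin{equation}
\label{ThetaDfn}
(\Theta_\alpha c)(g_1, \cdots, g_k) := \int_B c \big( \alpha (b, \tilde g_1), \alpha (b g_1, \tilde g_2), \cdots, \alpha (b g_1 \cdots g_{k-1}, \tilde g_k) \big) \, d\mu (b) .
\end{equation}
When $e_\alpha = 0$, this is the familiar pullback of a bounded cochain along a measurable cocycle (compare \cite{MonodShalom}).

\begin{lem}
\label{TraceLem}
For any $g_1, \cdots, g_{k+1} \in G$ there is a constant $C$, independent of $B$, $\alpha$ and $c$, such that
$$ \big| (\delta \Theta_\alpha c - \Theta_\alpha \delta c)(g_1, \cdots, g_{k+1}) \big| \leq C \tr (e_\alpha) \| c \| .$$
If $\tr (e_\alpha)$ can be made arbitrarily small, then $H \to G$ has the extension property.
\end{lem}
\begin{proof}
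Since $w_i$ acts trivially on $B$,
$$ \alpha (b, u w_i^{\pm 1} u^{-1}) = \alpha (b, u) \alpha (bu, w_i)^{\pm 1} \alpha (b, u)^{-1} .$$
Hence if $u v^{-1}$ is a product of $l$ conjugates of the $w_i^{\pm 1}$, then $\alpha (b, u) = \alpha (b, v)$ outside a set of measure at most $l \tr (e_\alpha)$.

Compare the two coboundaries face by face. The first faces agree because $\mu$ is invariant, and the last faces are identical. For the $i$-th inner face, apply the preceding observation to $\tilde g_i \tilde g_{i+1}$ and the chosen lift of $g_i g_{i+1}$. This gives the estimate. Applying the same observation to $h \in H$ and the chosen lift of its image shows that \eqref{Restrict} holds in the limit. The last claim follows from Lemma \ref{Limit}.
\end{proof}

\subsection{Coverings and subcomplexes}
The fundamental groupoid of a covering is the transformation groupoid of the action on its fibers. Here the measure is replaced by a cut-off function, and one recovers the usual averaging over amenable groups \cite{Gromov}.

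\begin{lem}
\label{Closure}
A tower $Y$ is admissible in each of the following cases.
\begin{enumerate}
\item The functor $\kappa$ extends to a functor $\Pi Y \to H$.
\item $Y$ is an increasing union of admissible subcomplexes $Y_j$.
\item $Y$ has an admissible finite or infinite cyclic cover.
\end{enumerate}
\end{lem}
\begin{proof}
In case (1), pull back along the extension.

In case (2), choose an edge path representing each element of $\Pi Y$. Define $\Theta_j c$ by the operator of $Y_j$ on tuples whose chosen paths lie in $Y_j$, and by zero on other tuples. Any finite set of paths and homotopies lies in $Y_j$ for large $j$, so Lemma \ref{Limit} applies.

In case (3), let $\hat \Theta$ be the operator of the cover. If the cover is finite, average $\hat \Theta c$ over the lifts of a tuple. If it is infinite cyclic with generator $t$, choose a lift $\hat y$ of each vertex $y$. For a tuple starting at $y$, let $\Theta_j c$ be the average over the lifts starting at $t^i \hat y$, $0 \leq i < j$. Only the first face contributes to $\delta \Theta_j c - \Theta_j \delta c$. If the lift of $\gamma_1$ starting at $\hat y$ ends at $t^l \hat y'$, this contribution is at most $2 |l| j^{-1} \| c \|$. Again Lemma \ref{Limit} applies.
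\end{proof}

\section{The Jacobian over an infinite cyclic cover}

\subsection{$L^2$-ranks and RFRS groups}
A group $\Gamma$ is \emph{RFRS} if it has a chain $\Gamma = \Gamma_0 \geq \Gamma_1 \geq \cdots$ of normal subgroups of finite index with trivial intersection, such that each $\Gamma_k \to \Gamma_k / \Gamma_{k+1}$ factors through a torsion-free abelian group. Such a group is \emph{locally indicable}: every non-trivial finitely generated subgroup maps onto $\bbZ$. In particular it is torsion-free.

We use the following facts about a locally indicable group $\Gamma$; see \cite{JL} and \cite[Chapter 10]{LueckBook}. The division closure $\cD_\Gamma$ of $\bbQ \Gamma$ in the algebra of affiliated operators is a division ring. The von Neumann rank of a matrix over $\bbQ \Gamma$ equals its rank over $\cD_\Gamma$. If $\Gamma'$ is normal of finite index, then $\cD_\Gamma = \cD_{\Gamma'} \otimes_{\bbQ \Gamma'} \bbQ \Gamma$. If $\Gamma = N \rtimes \langle t \rangle$, the inclusion of $\bbQ \Gamma$ in the twisted Laurent series field $\cD_N ((t))$ extends to $\cD_\Gamma$.

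We also use L\"uck's approximation theorem \cite{LueckApprox}: along a chain of finite index normal subgroups $\Gamma_k$ with trivial intersection, the von Neumann rank of a matrix over $\bbQ \Gamma$ is the limit of its rational ranks over $\bbQ [\Gamma / \Gamma_k]$, divided by $[\Gamma : \Gamma_k]$.

A map between finitely generated free modules over a rational group ring is called \emph{$L^2$-injective} if it is injective on the $\ell^2$-completions. For locally indicable $\Gamma$ this means that it is injective over $\cD_\Gamma$.

\begin{thm}[Kielak]
\label{KielakThm}
Let $\Gamma \neq 1$ be a finitely generated RFRS group with chain $(\Gamma_k)$. Let $\partial_0$ be a map of finitely generated free $\bbQ \Gamma$-modules which is an isomorphism over $\cD_\Gamma$. Then for some $k$ there is a decomposition $\Gamma_k = N \rtimes \langle t \rangle$ such that $\partial_0$, regarded as a map of $\bbQ \Gamma_k$-modules, is an isomorphism over both Novikov rings
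$$ R_+ := \bbQ N ((t)), \quad R_- := \bbQ N ((t^{-1})) .$$
\end{thm}

This is \cite[Theorem 5.2]{Kielak} for a complex with two terms. That theorem gives a non-empty open set of characters invariant under non-zero scalars, which therefore contains a primitive integral character and its negative. The finite index subgroup is a term of the given chain, since it is supplied by \cite[Theorem 4.13]{Kielak}.

\subsection{A cut-off trick}
Let $Y$ be a tower with finitely many cells outside $X_Y$, and let $\bar Y \to Y$ be a connected regular covering with group $\Gamma$. The rational chain complex of the pair $(\bar Y, X_{\bar Y})$ is a single map $\partial : C_2 \to C_1$ of finitely generated free $\bbQ \Gamma$-modules. In Example \ref{PresExam} it is the Fox Jacobian. Denote its cokernel by
$$ M := H_1 (\bar Y, X_{\bar Y} ; \bbQ) .$$
Every edge path in $\bar Y$ has a class in $M$.

\begin{lem}
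\label{Split}
Suppose that $\Gamma$ is finitely generated and RFRS with chain $(\Gamma_k)$, and that $\partial$ is $L^2$-injective. Then for some $k$ there is a homomorphism $\Gamma_k \to \bbZ$ whose kernel $N$ has the following properties.
\begin{enumerate}
\item $M$ embeds in a free $\bbQ N$-module.
\item Every finitely generated $\bbQ N$-submodule $M' \subset M$ has a $\bbQ N$-linear map to a free module whose kernel is $M' \cap \Ker (M \to \cD_\Gamma \otimes_{\bbQ \Gamma} M)$.
\end{enumerate}
\end{lem}
\begin{proof}
Both claims are clear if $\Gamma$ is trivial. Otherwise choose a maximal square submatrix of $\partial$ which is invertible over $\cD_\Gamma$. This gives a decomposition $C_1 = C' \oplus C''$ for which the component $\partial_0 : C_2 \to C'$ satisfies the hypothesis of Theorem \ref{KielakThm}. Take $k$, $N$ and $t$ from that theorem, put $R := \bbQ \Gamma_k$, and let $L_\pm$ be the inverse of $\partial_0$ over $R_\pm$.

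For (1) we follow \cite{Fisher}. Fix an $R$-basis of $C_2$, and let $\chi$ be the $\bbQ N$-linear operator which keeps the terms with non-negative powers of $t$. For $z \in C'$, the powers of $t$ are bounded below in $L_+ z$ and bounded above in $L_- z$. Hence
$$ L z := (1 - \chi) L_+ z + \chi L_- z $$
is a finite sum, and defines a $\bbQ N$-linear map $L : C' \to C_2$ with $L \partial_0 = \id$. So $\partial$ is split injective over $\bbQ N$, and $M$ is a direct summand of the free $\bbQ N$-module $C_1$.

For (2), put $\cE := \cD_N ((t))$. The module $R_+ \otimes_R M \cong R_+ \otimes_R C''$ is free, so it embeds in $\cE \otimes_R M$. So does the vector space $\cD_{\Gamma_k} \otimes_R M = \cD_\Gamma \otimes_{\bbQ \Gamma} M$. Therefore the maps from $M$ to $R_+ \otimes_R M$ and to $\cD_\Gamma \otimes_{\bbQ \Gamma} M$ have the same kernel. Taking coordinates in $R_+ \otimes_R C''$, and then coefficients of powers of $t$, exhibits it as the common kernel of a family of $\bbQ N$-linear maps $M \to \bbQ N$. Their restrictions to $M'$ lie in the finite dimensional right $\cD_N$-vector space $\Hom_{\bbQ N} (M', \cD_N)$. Finitely many of them span all the others, and these define the required map.
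\end{proof}

\subsection{From modules to trees}
Fix a connected regular covering $\bar W \to W$ such that
\begin{equation}
\label{Flat}
\kappa \text{ is trivial on all closed paths in } X_{\bar W} .
\end{equation}

\begin{dfn}
Let $\gamma$ be an edge path in a tower. Project it to $W$ and lift it to $\bar W$. We call $\gamma$ \emph{essential} if the end points of the lift lie in different components of $X_{\bar W}$. Otherwise we let $\kappa (\gamma)$ be the value of $\kappa$ on a path in $X_{\bar W}$ joining these end points.
\end{dfn}

By regularity and \eqref{Flat}, none of this depends on the choices made.

Recall the almost stability theorem \cite[Theorem III.8.5]{DD}. Let a group $N$ act on a set $E$ with finite stabilizers, and let $V$ be an $N$-invariant class of functions from $E$ to a non-empty set, under the relation of being equal outside a finite subset. Then $V$ is the vertex set of an $N$-tree with finite edge stabilizers.

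\begin{lem}
\label{Tree}
Let $Y$ be a tower and $\bar Y \to Y$ a connected regular covering with torsion-free group $N$, such that $\bar Y \to W$ lifts to $\bar W$. Suppose that there is a $\bbQ N$-linear map $\varphi$ from $H_1 (\bar Y, X_{\bar Y} ; \bbQ)$ to a free module which vanishes on closed paths and is non-zero on essential paths. Then $\kappa$ extends to $\Pi Y$. In particular $Y$ is admissible.
\end{lem}
\begin{proof}
Identify the free module with the finitely supported functions $E \to \bbQ$ on a free $N$-set $E$. Write $\varphi (y, y')$ for the value of $\varphi$ on any path from the vertex $y$ to the vertex $y'$, and fix a vertex $y_0$. The map $g \mapsto \varphi (y_0, g y_0)$ is a $1$-cocycle on $N$. The module $\bbQ^E$ of all functions is coinduced, so there is $f_0 \in \bbQ^E$ with $g f_0 - f_0 = \varphi (y_0, g y_0)$. Thus
$$ j (y) := f_0 + \varphi (y_0, y) $$
is an equivariant map from the vertices of $\bar Y$ to the class $V$ of $f_0$, and $V$ is $N$-invariant. Let $T$ be the tree given by the almost stability theorem. As $N$ is torsion-free, it acts freely on the oriented edges of $T$.

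If $j(y) = j(y')$, a path $\gamma$ from $y$ to $y'$ is not essential, and we put $\lambda (y, y') := \kappa (\gamma)$. This is independent of $\gamma$ because $\bar Y$ maps to $\bar W$. The function $\lambda$ is $N$-invariant, and $\lambda (y, y') \lambda (y', y'') = \lambda (y, y'')$ on each fiber of $j$.

For each oriented edge $e$ of $T$ whose initial vertex $v$ lies in the image of $j$, choose a point $q(e) \in j^{-1} (v)$, equivariantly. Given vertices $y, y'$ of $\bar Y$, take an edge path $e_1, \cdots, e_l$ in $T$ from $j(y)$ to $j(y')$, and set
$$ \alpha (y, y') := \lambda (y, q(e_1)) \, \lambda (q (\bar e_1), q(e_2)) \cdots \lambda (q (\bar e_l), y') .$$
Here $\bar e$ is the reversed edge, factors at vertices outside the image of $j$ are omitted, and $\alpha (y, y') := \lambda (y, y')$ if $l = 0$. Removing a backtrack does not change the product. As $T$ is a tree, $\alpha$ is well defined, and concatenating paths gives $\alpha (y, y') \alpha (y', y'') = \alpha (y, y'')$. Being $N$-invariant, $\alpha$ defines a functor $\Pi Y \to H$. An edge of $X_{\bar Y}$ has zero relative class, so its end points lie in one fiber of $j$, and $\alpha$ agrees with $\kappa$ on it.
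\end{proof}

\section{The extension property for three classes of equations}

\subsection{$L^2$-injective Jacobians}

\begin{thm}
\label{Main1}
Let $G$ be as in \eqref{Pres}. Suppose that $G$ is finitely generated and has an RFRS subgroup of finite index, that $H \to G$ is injective, and that the Fox Jacobian $\bbQ G^m \to \bbQ G^n$ is $L^2$-injective. Then $H \to G$ has the extension property.
\end{thm}
\begin{proof}
Let $(W, X)$ be as in Example \ref{PresExam} and let $\bar W$ be the universal cover. Condition \eqref{Flat} holds because $H \to G$ is injective. Apply Lemma \ref{Split}(1) to the covering $\bar W \to \Gamma \backslash \bar W$, where $\Gamma$ is the RFRS subgroup. We obtain $N$ and an embedding $\varphi$ of $M$ in a free $\bbQ N$-module. Closed paths are zero in $M$ since $\bar W$ is simply connected. Essential paths are non-zero in $M$, since their boundary in $H_0 (X_{\bar W} ; \bbQ)$ is non-zero. So $N \backslash \bar W$ is admissible by Lemma \ref{Tree}, and $W$ is admissible by Lemma \ref{Closure}(3).
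\end{proof}

\subsection{Nonsingular systems}
We now drop all assumptions on $G$, and only ask that the exponent sums of the equations be independent. One may pass to an RFRS quotient of $G$, but closed paths in the corresponding cover need not vanish in $M$. For this reason Lemma \ref{Split} will be used twice.

Fix a prime $p$. For a finitely generated group $A$, define
$$ A_0 := A, \quad A_{k+1} := \{ a \in A_k : \psi (a) \in p \bbZ \text{ for all } \psi \in \Hom (A_k, \bbZ) \}, \quad A_\infty := \bigcap_k A_k .$$
The $A_k$ are normal subgroups of $p$-power index, and a homomorphism $A \to A'$ maps $A_k$ into $A'_k$. In particular every homomorphism $A_k \to \bbZ$ vanishes on $A_\infty$, so $A / A_\infty$ is RFRS with chain $A_k / A_\infty$. Following Koberda and Suciu \cite{KS}, we say that $A$ is \emph{RFR$p$} if $A_\infty = 1$.

\begin{exam}
\label{ProP}
A finitely generated subgroup $A$ of a free pro-$p$ group of finite rank is RFR$p$. Indeed, the terms $U_k$ of the Frattini series have torsion-free abelianization, which gives $A_k \subset U_k$ by induction. This applies, for every $p$, to free groups and to finitely generated subgroups of parafree groups of finite rank, since the latter embed in their pro-$p$ completions, which are free.
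\end{exam}

The first part of the next lemma is the standard behavior of mod $p$ homology in $p$-covers.

\begin{lem}
\label{pTower}
Let $Y$ be a finite tower with $H_2 (Y, X_Y ; \bbF_p) = 0$, and put $A := \pi_1 (Y)$. Let $Y_k$ and $\bar Y$ be the covers belonging to $A_k$ and $A_\infty$. Write $\Gamma := A / A_\infty$ and $M := H_1 (\bar Y, X_{\bar Y} ; \bbQ)$.
\begin{enumerate}
\item $H_2 (Y_k, X_{Y_k} ; \bbF_p) = 0$ for all $k$, and the map $\partial$ of $\bar Y$ is $L^2$-injective.
\item If $A'$ is the fundamental group of a component of $X_Y$, the preimage of $A_\infty$ in $A'$ is $A'_\infty$.
\item A path $\gamma$ in $\bar Y$ is zero in $\cD_\Gamma \otimes M$ if and only if its image is zero in $H_1 (Y_k, X_{Y_k} ; \bbQ)$ for all $k$. This is the case for closed paths.
\end{enumerate}
\end{lem}
\begin{proof}
The ring $\Lambda_k := \bbZ_{(p)} [A / A_k]$ is local with residue field $\bbF_p$. Choose a maximal square submatrix of the relative boundary matrix of $Y$ which is invertible over $\bbF_p$. The corresponding submatrix for $Y_k$ is invertible over $\Lambda_k$. Hence the relative boundary map of $Y_k$ is split injective over $\Lambda_k$, and
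$$ M_k := H_1 (Y_k, X_{Y_k} ; \bbZ_{(p)}) $$
is a free $\Lambda_k$-module, with a basis given by the remaining edges. Together with L\"uck's theorem this proves (1).

It also shows that $H^2 (Y_k, X_{Y_k} ; \bbZ_{(p)}) = 0$. So every class in $H^1 (X_{Y_k} ; \bbZ)$ extends to $Y_k$ after multiplication by an integer prime to $p$. Suppose that the preimage of $A_k$ in $A'$ is $A'_k$. Then $A'_k$ is the fundamental group of a component of $X_{Y_k}$, and every homomorphism $A'_k \to \bbZ$ has such a multiple which factors through $A_k$. Hence the preimage of $A_{k+1}$ lies in $A'_{k+1}$. The other inclusion always holds, and (2) follows by induction.

For (3), let $\gamma_l \in M_l$ be the class of $\gamma$. Applying L\"uck's theorem to $\partial$, and to $\partial$ with the row $\gamma$ appended, gives
\begin{equation}
\label{RankLimit}
\dim_{\cD_\Gamma} \cD_\Gamma \gamma = \lim_{l \to \infty} \frac{\dim_\bbQ \bbQ [A / A_l] \gamma_l}{[A : A_l]} .
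\end{equation}
This vanishes if all $\gamma_l$ do. Otherwise $\gamma_l \neq 0$ for all large $l$, and the largest integer $s_l$ with $\gamma_l \in p^{s_l} M_l$ is non-increasing. Choose $k$ such that $s_l = s$ for all $l \geq k$. Now $M_l$ is free over the local ring $\bbZ_{(p)} [A_k / A_l]$, and its reduction to the residue field is $M_k / p M_k$. The image of $p^{-s} \gamma_l$ there is non-zero. So one coordinate of $p^{-s} \gamma_l$ is a unit, and this element generates a free submodule over that ring. The limit in \eqref{RankLimit} is therefore at least $[A : A_k]^{-1}$.

Finally, a closed path represents an element of $A_\infty$. It is killed by all homomorphisms $A_k \to \bbZ$, hence is rationally null-homologous in $Y_k$.
\end{proof}

We note that the condition $H_2 (Y, X_Y ; \bbF_p) = 0$ passes to subcomplexes. It also passes to infinite cyclic covers, since a matrix over $\bbF_p [t^{\pm 1}]$ which is injective at $t = 1$ is injective.

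\begin{lem}
\label{FiniteCase}
Suppose that $W$ is finite, that $H_2 (W, X ; \bbF_p) = 0$, and that the image under $\kappa$ of the fundamental group of each component of $X$ is RFR$p$. Then $W$ is admissible.
\end{lem}
\begin{proof}
Apply Lemma \ref{pTower} to $W$, obtaining $\bar W$, $\Gamma$ with its chain $(\Gamma_k)$, and $M$. By part (2) of that lemma and the hypothesis on $\kappa$, condition \eqref{Flat} holds. We use this $\bar W$ to define essential paths. By Lemma \ref{Split}(1), $M$ embeds in a free $\bbQ N$-module, where $N$ is the kernel of a homomorphism $\Gamma_k \to \bbZ$. By Lemma \ref{Closure}, it suffices to prove that every finite connected subcomplex $Y \subset N \backslash \bar W$ is admissible.

By Lemma \ref{pTower}(1) and the preceding note, $H_2 (Y, X_Y ; \bbF_p) = 0$. Apply Lemma \ref{pTower} again, now to $Y$, and denote the results by $Y_l$, $\bar Y$, $\Gamma_Y$ and $M_Y$. The homomorphism $\pi_1 (Y) \to N$ maps $\pi_1 (Y)_l$ into $N \cap \Gamma_l$. Hence the inclusion of $Y$ lifts to compatible maps
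$$ \bar Y \to \bar W, \quad Y_l \to (N \cap \Gamma_l) \backslash \bar W .$$
Let $\gamma$ be an essential path in $\bar Y$. Its image in $M$ is non-zero. Since $M$ embeds in a free $\bbQ N$-module and the groups $N \cap \Gamma_l$ have trivial intersection, this image is still non-zero in the $(N \cap \Gamma_l)$-coinvariants of $M$ for large $l$. These coinvariants are the relative first homology of $(N \cap \Gamma_l) \backslash \bar W$. It follows that $\gamma$ is non-zero in $H_1 (Y_l, X_{Y_l} ; \bbQ)$. By Lemma \ref{pTower}(3), the map
\begin{equation}
\label{Separate}
M_Y \to \cD_{\Gamma_Y} \otimes M_Y
\end{equation}
therefore vanishes on closed paths and is non-zero on essential paths.

Let $N' \subset \Gamma_Y$ be given by Lemma \ref{Split} for $\bar Y \to Y$. Using Lemma \ref{Closure} once more, it suffices to treat a finite connected subcomplex $Y' \subset N' \backslash \bar Y$. Let $\bar Y' \subset \bar Y$ be a component of its preimage, with stabilizer $N'' \subset N'$. The edges of $\bar Y'$ generate a finitely generated $\bbQ N'$-submodule of $M_Y$. Lemma \ref{Split}(2) maps this submodule to a free $\bbQ N'$-module, with the same kernel as \eqref{Separate}. A free $\bbQ N'$-module is free over $\bbQ N''$. Thus Lemma \ref{Tree} applies to $\bar Y' \to Y'$, and $Y'$ is admissible.
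\end{proof}

\begin{thm}
\label{Main2}
Let $G$ be as in \eqref{Pres}, and suppose that the $m \times n$ matrix of exponent sums of the $x_j$ in the $w_i$ has rank $m$ over $\bbF_p$. Suppose that there is a homomorphism $\theta : H \to \bbZ$ such that all finitely generated subgroups of $\Ker (\theta)$ are RFR$p$. Then $H \to G$ has the extension property.
\end{thm}
\begin{proof}
Let $(W, X)$ be as in Example \ref{PresExam}. Then $H_2 (W, X ; \bbF_p) = 0$ and $H^2 (W, X ; \bbZ)$ is finite. So a non-zero multiple of $\theta$ extends to $G$. Let $\hat W$ be the cover belonging to the kernel of the extension; it is trivial or infinite cyclic. Every finite connected subcomplex of $\hat W$ satisfies the hypotheses of Lemma \ref{FiniteCase}. Now apply Lemma \ref{Closure}.
\end{proof}

If $H$ is free or free-by-$\bbZ$, any prime can be used, and it suffices that the exponent sums have rank $m$ over $\bbQ$.

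\subsection{One equation}
For a single equation we need no residual properties, and we solve the equation directly over a transformation groupoid. We use the following results of Brodskii \cite{Brodskii} and Howie \cite{Howie}. Let $H$ be locally indicable, and let
\begin{equation}
\label{Word}
w = x^{\epsilon_1} h_1 \cdots x^{\epsilon_l} h_l , \quad l \geq 1, \quad \epsilon_i = \pm 1, \quad h_i \in H \setminus \{ 1 \} ,
\end{equation}
be an element of $H * \langle x \rangle$ which is not a proper power. Then $(H * \langle x \rangle) / \ncl{w}$ is locally indicable, and no non-empty proper subword of \eqref{Word} is trivial in it.

\begin{lem}
\label{Holes}
Let $S$ be a non-empty finite subset of a locally indicable group $G$. There is $s_* \in S$ with the following property. For every $\varepsilon > 0$ there are a measure preserving action of $G$ on a probability space $(B, \mu)$ and a set $Z \subset B$ with $\mu (Z) < \varepsilon$, which meets every infinite sequence
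$$ b, \quad b t_1, \quad b t_1 t_2, \quad \cdots \qquad (t_i \in s_*^{-1} S \setminus \{ 1 \}) .$$
\end{lem}
\begin{proof}
Put $S_0 := S$. As long as $|S_j| > 1$, let $G_j$ be the subgroup generated by $S_j^{-1} S_j$, choose a non-zero homomorphism $\xi_j : G_j \to \bbZ$, and put
$$ S_{j+1} := \{ s \in S_j : \xi_j (s^{-1} s') \geq 0 \text{ for all } s' \in S_j \} .$$
This is a non-empty proper subset of $S_j$, so we reach a set $S_d = \{ s_* \}$. The sets $T_j := s_*^{-1} (S_j \setminus S_{j+1})$, $j < d$, partition $s_*^{-1} S \setminus \{ 1 \}$. We have $T_i \subset G_j$ for $i \geq j$, and $\xi_j$ is positive on $T_j$ and zero on $T_i$ for $i > j$. Let $K$ be an integer which bounds $\xi_j$ on $T_j$ for all $j$.

For a large integer $L$, let $B_j$ be the set of functions $\beta : G \to \bbZ / L$ with $\beta (g g') = \beta (g) + \xi_j (g')$ for all $g' \in G_j$. It is a coset of the compact group $(\bbZ / L)^{G / G_j}$, and the action $(\beta g)(g') := \beta (g g')$ preserves its Haar measure. Put
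$$ B := \prod_{j < d} B_j , \quad Z := \{ (\beta_j) : \beta_j (1) \in \{ 0, \cdots, K - 1 \} \text{ for some } j \} .$$
Then $\mu (Z) \leq dK / L$. Given an infinite sequence, let $j$ be the least index such that $t_i \in T_j$ infinitely often. From some point on, each step increases $\beta_j (1)$ by an amount between $0$ and $K$, which is positive infinitely often. So the sequence meets $Z$.
\end{proof}

Singling out an extreme edge of the relator in this way goes back to Magnus and to Howie; see also the slim structures of Helfer and Wise \cite{HelferWise}.

\begin{thm}
\label{Main3}
Let $H$ be locally indicable, and let $w \in H * F(x_1, \cdots, x_n)$ be an element which is not conjugate into $H$. Then $H \to (H * F(x_1, \cdots, x_n)) / \ncl{w}$ has the extension property.
\end{thm}
\begin{proof}
Take $w$ cyclically reduced, and let $x$ be a variable occurring in it. Let $H^+$ be the free product of $H$ with the free group on the other variables and a new letter $y$. After substituting $xy$ for $x$ and conjugating, $w$ becomes a power of a word $w^+$ of the form \eqref{Word} over $H^+$, which is not itself a proper power. There is a retraction $H^+ \to H$, and the group in the statement maps to $(H^+ * \langle x \rangle) / \ncl{w^+}$ compatibly with $H$. We may therefore assume that $n = 1$, and that $w$ is as in \eqref{Word} and not a proper power. Let $G$ be the quotient.

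Let $s_i \in G$ be the image of the prefix of $w$ which ends just before the letter $x^{\epsilon_i}$ if $\epsilon_i = 1$, and just after it if $\epsilon_i = -1$. By the results quoted above, $G$ is locally indicable and $s_1, \cdots, s_l$ are distinct. Take $s_*$, $B$ and $Z$ from Lemma \ref{Holes} for this set. The cocycle defined by a measurable map $a : B \to H$ satisfies
\begin{equation}
\label{Equation}
\alpha (b s_*^{-1}, w) = a (b s_*^{-1} s_1)^{\epsilon_1} h_1 \cdots a (b s_*^{-1} s_l)^{\epsilon_l} h_l .
\end{equation}
Exactly one index has $s_i = s_*$. Hence the equation $\alpha (b s_*^{-1}, w) = 1$ expresses $a(b)$ as a word in the $h_i$ and the values $a(bt)$, $t \in s_*^{-1} S \setminus \{ 1 \}$.

Put $a(b) := 1$ for $b \in Z$, and use this expression for $b \notin Z$. By Lemma \ref{Holes} and K\"onig's lemma, the recursion ends after finitely many steps at every point. It thus defines a measurable map $a$, for which \eqref{Equation} is trivial whenever $b \notin Z$. Consequently $\tr (e_\alpha) \leq \mu (Z) < \varepsilon$, and Lemma \ref{TraceLem} completes the proof.
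\end{proof}

\section{Stable commutator length and simplicial volume}

\subsection{The isometry conjecture}
Let $H$ be a finitely generated subgroup of a finitely generated free group $F$. Write $du$ for the Fox gradient of $u \in F$, that is, the chain from $1$ to $u$ in the Cayley tree. The subgroup $H$ is \emph{$L^2$-independent} if the gradients of a basis of $H$ are linearly independent over $\cD_F$. Jaikin-Zapirain \cite[Corollary 1.2]{Jaikin} proved that this holds exactly when $H$ is \emph{compressed}, meaning that it lies in no subgroup of $F$ of smaller rank. For rank two there is the following direct argument.

\begin{lem}
\label{RankTwo}
If $u, v \in F$ do not commute, then $\langle u, v \rangle$ is $L^2$-independent.
\end{lem}
\begin{proof}
Fix a bi-invariant order on $F$; after inverting, we may assume $u, v > 1$. By Hughes' uniqueness theorem, $\cD_F$ embeds over $\bbQ F$ in the field of Malcev--Neumann series (see \cite{JL}). Suppose that $dv = \lambda \, du$. Taking boundaries gives $v - 1 = \lambda (u - 1)$, so that
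$$ \sum_{i \geq 0} u^i du = (1 - u)^{-1} du = (1 - v)^{-1} dv = \sum_{i \geq 0} v^i dv .$$
As locally finite chains in the Cayley tree, the two sums are the rays from $1$ to the attracting fixed points of $u$ and of $v$. Elements of a free group with a common fixed point at infinity commute.
\end{proof}

Let $B_1 (G)$ be the space of real $1$-boundaries in the bar complex of $G$, with the filling norm $| z |_G := \inf \{ \| y \|_1 : \partial y = z \}$. By Bavard's formula \cite[Lemma 2.69 and Section 2.6]{Calegari},
\begin{equation}
\label{Bavard}
\scl_G \Big( \sum_i t_i g_i \Big) = \lim_{k \to \infty} \frac{1}{4k} \Big| \sum_i t_i g_i^k \Big|_G .
\end{equation}

\begin{thm}
\label{SclThm}
Let $H$ be a compressed, or equivalently $L^2$-independent, subgroup of $F$. Then $H \to F$ has the extension property, and $\scl_F (z) = \scl_H (z)$ for all $z \in B_1 (H)$. In particular, every injective homomorphism from $F_2$ to a free group preserves stable commutator length.
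\end{thm}
\begin{proof}
Let $x_1, \cdots, x_n$ be a basis of $F$, and write a basis of $H$ as $h_i = u_i (x_1, \cdots, x_n)$. Then $F$ has the form \eqref{Pres} with $w_i = u_i h_i^{-1}$, and the rows of the Fox Jacobian are the $du_i$. Free groups are RFRS, so Theorem \ref{Main1} gives an extension operator $\Theta$.

Let $z = \partial y_0$, where $y_0$ is a $2$-chain of $H$. By the Hahn--Banach theorem there is a $1$-cochain $\phi$ on $H$ with $\| \delta \phi \| \leq 1$ and $\phi (z) = | z |_H$. Let $y$ be any $2$-chain of $F$ with $\partial y = z$. As $H_2 (F ; \bbR) = 0$, the cocycle $\Theta \delta \phi$ vanishes on $y - y_0$. Hence
$$ | z |_H = (\delta \phi)(y_0) = (\Theta \delta \phi)(y) \leq \| y \|_1 .$$
Thus $| z |_H = | z |_F$, and \eqref{Bavard} gives the equality of stable commutator lengths. The last claim follows from Lemma \ref{RankTwo}; if the target has infinite rank, first retract it onto a finitely generated free factor containing the image.
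\end{proof}

\begin{cor}
Every injective homomorphism from $F_2$ to a residually free group preserves stable commutator length. This includes the fundamental groups of closed orientable surfaces.
\end{cor}
\begin{proof}
Map the target to a free group so that the commutator of the two generators survives. The composition is injective, hence preserves $\scl$, and neither factor increases $\scl$.
\end{proof}

\subsection{Ribbon concordance}
Let $E$ be a compact oriented $3$-manifold whose boundary consists of tori. By \cite{Gromov} and \cite{BBFIPP}, if $Y'$ is a subcomplex of a countable CW complex $Y$, and its components have amenable fundamental groups, then
\begin{equation}
\label{Relative}
H_b^3 (Y, Y') \to H_b^3 (Y) \cong H_b^3 (\pi_1 (Y))
\end{equation}
is an isometric isomorphism. So a homomorphism $\pi_1 (E) \to G$ and a class $c \in H_b^3 (G)$ give a number $c(E)$, by evaluation on the relative fundamental class. It depends only on the conjugacy class of the homomorphism, and
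\begin{equation}
\label{Pairing}
| c(E) | \leq \| c \| \, \| E, \partial E \| .
\end{equation}
By duality, there is $c \in H_b^3 (\pi_1 (E))$ with $\| c \| \leq 1$ and $c(E) = \| E, \partial E \|$. Applying \eqref{Relative} to a union of tori shows that $c(E)$ is additive under gluing along tori.

If $K_1 \geq K_0$, the exterior of the concordance is obtained from $E_0 \times [0, 1]$ by attaching $n$ one-handles and $n$ two-handles, and has the homology of $E_0$ \cite{Gordon}. Here $E_i$ is the exterior of $K_i$, and $n$ is the number of saddles. Its fundamental group therefore has the form \eqref{Pres}, with $H = \pi_1 (E_0)$, $m = n$, and exponent sums of determinant $\pm 1$.

\begin{thm}
\label{RibbonThm}
Let $K_1 \geq K_0$. Then $\| K_1 \| \geq \| K_0 \|$ in each of the following cases.
\begin{enumerate}
\item For some prime $p$, all finitely generated subgroups of the commutator subgroup of $\pi_1 (E_0)$ are RFR$p$. This holds if $K_0$ is fibered or two-bridge.
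\item The concordance has one saddle, or is a composition of such concordances.
\end{enumerate}
\end{thm}
\begin{proof}
The commutator subgroup is free for a fibered knot. For a two-bridge knot it is an ascending union of parafree groups of finite rank, as asserted by Mayland and proved by Johnson \cite{Johnson}. So Example \ref{ProP} applies to both.

In case (2) it suffices to treat one saddle. Let $G$ be the fundamental group of the exterior of the concordance. Then $\pi_1 (E_0) \to G$ has the extension property: by Theorem \ref{Main2} in case (1), and by Theorem \ref{Main3} in case (2), since knot groups are locally indicable \cite{HowieShort}. Hence there is $c \in H_b^3 (G)$ with $\| c \| \leq 1$ and $c (E_0) = \| K_0 \|$. The boundary of the exterior is the union of $E_1$ and $-E_0$ along a torus, and $c$ vanishes on it. So $c (E_1) = c (E_0)$, and \eqref{Pairing} gives the claim.
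\end{proof}

\begin{cor}
If $K$ is any band sum of the two components $K'$, $K''$ of a split link, then $\| K \| \geq \| K' \| + \| K'' \|$.
\end{cor}
\begin{proof}
Let $E'$, $E''$, $E$ be the exteriors, and let $\mu' \in \pi_1 (E')$ and $\mu'' \in \pi_1 (E'')$ be meridians, oriented compatibly with $K$. The band defines a cobordism from the link to $K$, which is a pair of pants $P$. Its exterior has fundamental group
$$ G = (\pi_1 (E') * \pi_1 (E'')) / (\mu' = u \mu'' u^{-1}) $$
for some word $u$. The boundary of this exterior is glued along tori from $E$, $-(E' \# E'')$ and $P \times S^1$. The last piece has simplicial volume zero. Hence $c(E) = c(E') + c(E'')$ for all $c \in H_b^3 (G)$.

Let $H := \pi_1 (E') *_{\mu' = \mu''} \pi_1 (E'')$ be the group of $K' \# K''$, whose exterior is glued from $E'$, $E''$ and $P \times S^1$. Simplicial volume is additive under connected sum of knots \cite{Soma}. So there is $c \in H_b^3 (H)$ with $\| c \| \leq 1$ and $c(E') + c(E'') = \| K' \| + \| K'' \|$.

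Map $\pi_1 (E') * \pi_1 (E'')$ to $H * \langle x \rangle$ by $g' \mapsto g'$ and $g'' \mapsto x^{-1} g'' x$, and let $\tilde u$ be the image of $u$. This induces a homomorphism from $G$ to $(H * \langle x \rangle) / \ncl{x^{-1} \tilde u}$. The relator has exponent sum $-1$. By Theorem \ref{Main3}, $c$ extends to this group with norm at most one. Pull the extension back to $G$ and apply \eqref{Pairing}.
\end{proof}

\section{Concluding remarks}
We have shown that a retraction which exists only up to an error of small trace suffices to extend bounded cocycles isometrically. This proves the isometry conjecture (Theorem \ref{SclThm}) and answers Gordon's question in the cases of Theorem \ref{RibbonThm}.

The general case of \eqref{GordonQ} would follow if Theorem \ref{Main2} held for all locally indicable groups $H$. Neither of our methods gives this. For a hyperbolic knot one would like to begin with a finite cover of $E_0$ which fibers. However, the relative second homology of a corresponding cover of $W$ need not vanish, and Lemma \ref{pTower} then does not apply. In Theorem \ref{Main3}, on the other hand, several relators may have the same extreme edge, and the recursion \eqref{Equation} is then overdetermined. It would be interesting to know whether two nonsingular equations over a locally indicable group can decrease the $\ell^1$-seminorm of a homology class.

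\begin{thebibliography}{99}

\bibitem{AgolRen}
I.~Agol and Q.~Ren.
\newblock Ribbon concordance of fibered knots and compressions of surface homeomorphisms.
\newblock Preprint, 2026.

\bibitem{AGS}
S.~Azzali, S.~Goette, and T.~Schick.
\newblock Large time limit and local $L^2$-index theorems for families.
\newblock {\em J. Noncommut. Geom.}, {\bf 9}:621--664, 2015.

\bibitem{Brodskii}
S.D. Brodskii.
\newblock Equations over groups, and groups with one defining relation.
\newblock {\em Siberian Math. J.}, {\bf 25}:235--251, 1984.

\bibitem{BBFIPP}
M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini, and M.B. Pozzetti.
\newblock Isometric embeddings in bounded cohomology.
\newblock {\em J. Topol. Anal.}, {\bf 6}:1--25, 2014.

\bibitem{Calegari}
D.~Calegari.
\newblock {\em scl}, volume 20 of {\em MSJ Memoirs}.
\newblock Mathematical Society of Japan, 2009.

\bibitem{CW}
D.~Calegari and A.~Walker.
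\newblock Isometric endomorphisms of free groups.
\newblock {\em New York J. Math.}, {\bf 17}:713--743, 2011.

\bibitem{DD}
W.~Dicks and M.J. Dunwoody.
\newblock {\em Groups acting on graphs}.
\newblock Cambridge University Press, 1989.

\bibitem{Fisher}
S.P. Fisher.
\newblock On the cohomological dimension of kernels of maps to $\mathbb Z$.
\newblock Preprint, 2024.

\bibitem{FPS}
R.~Frigerio, M.B. Pozzetti, and A.~Sisto.
\newblock Extending higher-dimensional quasi-cocycles.
\newblock {\em J. Topol.}, {\bf 8}:1123--1155, 2015.

\bibitem{Gordon}
C.McA. Gordon.
\newblock Ribbon concordance of knots in the 3-sphere.
\newblock {\em Math. Ann.}, {\bf 257}:157--170, 1981.

\bibitem{Gromov}
M.~Gromov.
\newblock Volume and bounded cohomology.
\newblock {\em Publ. Math. IH\'ES}, {\bf 56}:5--99, 1982.

\bibitem{HelferWise}
J.~Helfer and D.T. Wise.
\newblock Counting cycles in labeled graphs: the nonpositive immersion property for one-relator groups.
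\newblock {\em Int. Math. Res. Not.}, (9):2813--2827, 2016.

\bibitem{Howie}
J.~Howie.
\newblock On locally indicable groups.
\newblock {\em Math. Z.}, {\bf 180}:445--461, 1982.

\bibitem{HowieShort}
J.~Howie and H.~Short.
\newblock The band-sum problem.
\newblock {\em J. London Math. Soc.}, {\bf 31}:571--576, 1985.

\bibitem{HullOsin}
M.~Hull and D.~Osin.
\newblock Induced quasicocycles on groups with hyperbolically embedded subgroups.
\newblock {\em Algebr. Geom. Topol.}, {\bf 13}:2635--2665, 2013.

\bibitem{Jaikin}
A.~Jaikin-Zapirain.
\newblock Free groups are $L^2$-subgroup rigid.
\newblock arXiv:2403.09515.

\bibitem{JL}
A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez.
\newblock The strong Atiyah and L\"uck approximation conjectures for one-relator groups.
\newblock {\em Math. Ann.}, {\bf 376}:1741--1793, 2020.

\bibitem{Johnson}
J.~Johnson.
\newblock Residual torsion-free nilpotence, bi-orderability, and two-bridge links.
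\newblock {\em Canad. J. Math.}, {\bf 76}, 2024.

\bibitem{Kielak}
D.~Kielak.
\newblock Residually finite rationally solvable groups and virtual fibring.
\newblock {\em J. Amer. Math. Soc.}, {\bf 33}:451--486, 2020.

\bibitem{KS}
T.~Koberda and A.I. Suciu.
\newblock Residually finite rationally $p$ groups.
\newblock {\em Commun. Contemp. Math.}, {\bf 22}, 2020.

\bibitem{LueckApprox}
W.~L\"uck.
\newblock Approximating $L^2$-invariants by their finite-dimensional analogues.
\newblock {\em Geom. Funct. Anal.}, {\bf 4}:455--481, 1994.

\bibitem{LueckBook}
W.~L\"uck.
\newblock {\em $L^2$-invariants: theory and applications to geometry and $K$-theory}.
\newblock Springer-Verlag, 2002.

\bibitem{Marchand}
A.~Marchand.
\newblock Isometric embeddings of surfaces for scl.
\newblock Preprint, 2023.

\bibitem{MonodShalom}
N.~Monod and Y.~Shalom.
\newblock Orbit equivalence rigidity and bounded cohomology.
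\newblock {\em Ann. of Math.}, {\bf 164}:825--878, 2006.

\bibitem{SoSu}
B.K. So and G.~Su.
\newblock Non-commutative analytic torsion form on the transformation groupoid convolution algebra.
\newblock Preprint, 2017.

\bibitem{Soma}
T.~Soma.
\newblock The Gromov invariant of links.
\newblock {\em Invent. Math.}, {\bf 64}:445--454, 1981.

\end{thebibliography}

\end{document}
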